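\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bN}{\mathbf N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\sd}{\mathsf d}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
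\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Long-time tails of the Langevin gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of return to equilibrium for infinitely many Langevin particles in $\R^d$, $d\ge1$, with a smooth repulsive pair potential of finite range, at a fixed activity below an explicit threshold. The space-time correlation of two local observables is an explicit multiple of a heat kernel, up to an error $O(t^{-d/2-\delta})$ that is uniform in space. In particular, the variance of the semigroup decays at the optimal rate $t^{-d/2}$, with the constant predicted by fluctuating hydrodynamics. The result holds for every positive friction, and also for interacting Brownian particles. The proof combines an interpolation inequality of Nash type on a torus slightly larger than the diffusive length with a finite-size estimate obtained by analytic continuation of the resolvent.
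\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Interacting particles suspended in a medium at unit temperature obey the Langevin equations
\begin{equation}\label{LG}
\left\{\begin{aligned}
dx_i&=v_i\,dt,\\
dv_i&=-\sum_{j\ne i}\nabla V(x_i-x_j)\,dt-\gamma v_i\,dt+\sqrt{2\gamma}\,dW_i,\qquad i\in\mathbb N.
\end{aligned}\right.
\end{equation}
Here $x_i,v_i\in\R^d$ are the position and the velocity of the $i$-th particle, $\gamma>0$ is the friction, and the $W_i$ are independent Brownian motions. If inertia is neglected, one obtains interacting Brownian particles,
\begin{equation}\label{BP}
dx_i=-\sum_{j\ne i}\nabla V(x_i-x_j)\,dt+\sqrt2\,dW_i .
\end{equation}
We assume that $V\in C^3(\R^d)$ is even, nonnegative and supported in the unit ball, with $V(0)>0$. We fix an activity $z>0$ such that
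\begin{equation}\label{activity}
z\kappa<\frac13,\qquad \kappa:=\int_{\R^d}\big(1-e^{-V(x)}\big)\,dx .
\end{equation}
There is then a unique grand canonical Gibbs measure $\mu$, under which the velocities are independent standard Gaussians. An \emph{equilibrium solution} is a continuous adapted solution whose configuration $\omega_t=\{(x_i(t),v_i(t))\}$ has law $\mu$ at every time. Such solutions were constructed by Olla and Tremoulet \cite{OT} for \eqref{LG} and by Lang \cite{La} for \eqref{BP}; see \cite{CG} for singular potentials. We write $P_tf=\E[f(\omega_t)\,|\,\omega_0]$.

This paper concerns the speed at which $P_tf$ converges to $\mu(f)$ for a local function $f$. Since particles are conserved, a local excess of density can disappear only by diffusion. One therefore expects the long-time tail
\begin{equation}\label{prediction}
\Var_\mu(P_tf)\sim \chi\Big(\frac{d\mu(f)}{d\rho}\Big)^2(8\pi Dt)^{-d/2},
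\end{equation}
where $\rho$ is the density, $\chi$ the compressibility and $D$ the bulk diffusion coefficient.

Most of what is known concerns reversible lattice models. Bertini and Zegarlinski \cite{BZ} obtained the rate $t^{-d/2}$ for symmetric exclusion from a generalized Nash inequality. Janvresse, Landim, Quastel and Yau \cite{JLQY} proved \eqref{prediction} for zero-range processes, and Gu and Yang \cite{GY} recently proved it for non-gradient exclusion processes. Landim and Yau \cite{LY} treated a Ginzburg--Landau model up to a logarithmic factor. In these works the invariant measure is a product measure. For Kawasaki dynamics with a mixing Gibbs measure, Cancrini, Cesi and Roberto \cite{CCR} proved the upper bound $t^{-d/2+\eps}$. In the continuum, Gu \cite{Gu} proved the upper bound $t^{-d/2}(\log t)^C$ for uniformly elliptic systems that are reversible for the Poisson measure; see also \cite{GMN}.

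For the systems \eqref{BP} and \eqref{LG}, Spohn \cite{Sp} and Olla and Tremoulet \cite{OT} showed that the diffusively rescaled density fluctuations have a Gaussian limit at small activity. This identifies $D$. It does not give \eqref{prediction}, because a scaling limit of this kind sees only wave numbers of order $t^{-1/2}$, whereas \eqref{prediction} requires that all the remaining wave numbers together contribute $o(t^{-d/2})$. To our knowledge, \eqref{prediction} has remained open for both systems. We prove it here, together with the corresponding statement for space-time correlations.

\smallskip
\noindent\textbf{Notation.} $B_\ell$ is the ball of radius $\ell$ centred at $0$, $N(B)$ is the number of particles in $B$, and $\tau_xf(\omega)=f(\{(x_i-x,v_i)\})$. A measurable function $f$ is \emph{local} if, for some $\ell,q,C$, it depends only on the particles in $B_\ell$ and satisfies $|f|\le C\fm^q$, where $\fm(\omega)=1+\sum_{x_i\in B_\ell}(1+|v_i|)$. An \emph{observable} is a real local function such that
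\begin{equation}\label{Lip}
|f(\omega)-f(\omega')|\le C\big(\fm(\omega)+\fm(\omega')\big)^q\sum_i\big(|x_i-x_i'|+|v_i-v_i'|\big)
\end{equation}
for all labelled configurations with the same finite number of particles. The smeared densities of mass, momentum, energy and stress are observables, and so are polynomials and Lipschitz functions of them. Observables are dense in the real space $L^2(\mu)$. We fix $\zeta\in C_c^\infty(B_1)$ with $\int\zeta=1$, put $n_\zeta=\sum_i\zeta(x_i)$, and define
\begin{equation}\label{coefficients}
\rho=\mu(n_\zeta),\qquad a(f)=\lim_{\ell\to\infty}\Cov_\mu\big(f,N(B_\ell)\big),\qquad \chi=a(n_\zeta),\qquad D=\frac{\rho}{\gamma\chi}.
\end{equation}
We check in Section \ref{sec:eq} that $\rho$ and $\chi$ are positive. Finally, $G_t(x)=(4\pi Dt)^{-d/2}e^{-|x|^2/(4Dt)}$.
\smallskip

Our main result is as follows.

\begin{theorem}\label{main}
Let $d\ge1$ and $\gamma>0$, assume \eqref{activity}, and set $\delta=1/(160d)$. For all observables $f,g$ there is a constant $C$ such that every equilibrium solution of \eqref{LG} satisfies, for all $t\ge1$,
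\begin{equation}\label{main1}
\Big\Vert P_tf-\mu(f)-\frac{a(f)}{\chi}\Big(\sum_iG_t(x_i)-\rho\Big)\Big\Vert_{L^2(\mu)}\le Ct^{-d/4-\delta}
\end{equation}
and
\begin{equation}\label{main2}
\sup_{x\in\R^d}\Big|\Cov\big(\tau_xg(\omega_0),f(\omega_t)\big)-\frac{a(f)a(g)}{\chi}\,G_t(x)\Big|\le Ct^{-d/2-\delta}.
\end{equation}
The same estimates hold for \eqref{BP}, with $D=\rho/\chi$ and with observables depending only on the positions.
\end{theorem}

The variance of $\sum_iG_t(x_i)$ is $\chi G_{2t}(0)+O(t^{-(d+1)/2})$, by the exponential decay of static correlations. Hence \eqref{main1} has the following consequence.

\begin{corollary}
For both systems and every observable $f$,
\begin{equation}\label{main3}
\Var_\mu(P_tf)=\frac{a(f)^2}{\chi\,(8\pi Dt)^{d/2}}+O\big(t^{-d/2-\delta}\big).
\end{equation}
\end{corollary}

\begin{remark}
The usual thermodynamic identities give $a(f)=\chi\,d\mu(f)/d\rho$, so \eqref{main3} is \eqref{prediction}. They also show that $\gamma D$ is the derivative of the pressure with respect to the density. The rate is attained by $f=n_\zeta$.
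\end{remark}

\begin{remark}
For $f=g=n_\zeta$, the estimate \eqref{main2} is a local limit theorem for the van Hove correlation function. For $g\ge0$ with $\mu(g)=1$, it describes the return to equilibrium from the locally perturbed state $g\,d\mu$.
\end{remark}

\begin{remark}
The density is fixed, and neither a mean-field nor a dilute limit is taken. Condition \eqref{activity} includes the range $z\kappa\le0.28/e$ of \cite{Sp}. The constant $1/3$ is needed only in Lemma \ref{poincare}; elsewhere $z\kappa<1$ suffices. We have not tried to optimize $\delta$.
\end{remark}

To explain the proof, we recall Nash's argument \cite{Na} for the heat equation. Splitting the frequencies at $|k|=k_0$ gives
\[
\norm{u}_{L^2}^2\le Ck_0^d\norm{\hat u}_{L^\infty}^2+k_0^{-2}\norm{\nabla u}_{L^2}^2 .
\]
The weak norm $\norm{\hat u}_{L^\infty}$ does not increase, and the last term is controlled by the dissipation. Algebraic decay follows. The particle dynamics also commutes with translations, so the Fourier components of $P_tf$ with respect to the translation group have nonincreasing norms. There are three obstacles to going further.

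First, the Dirichlet form does not control the total wave number, since many slow density modes can add up to a fast one. We prove a substitute on a torus of side $L$ (Lemma \ref{translation}), by conditioning on the numbers of particles in large cubes and smoothing in these numbers. It is effective for times $t\ge L^{2-\eta}$, where $\eta$ is small. Conditioning on block densities and comparing a function with its translates are ideas from \cite{JLQY}. As in \cite{GY}, a fixed gain of a power absorbs all losses of order $L^\eps$.

Second, \eqref{LG} dissipates only in the velocities, and the Hessian of the energy is not bounded uniformly in the number of particles. We recover the full gradient from a Bismut formula of the type given in \cite{GW}. The Hessian then enters only through the maximal local density, which is at most $L^\eps$ with overwhelming probability.

Third, a torus of side slightly larger than $\sqrt t$ must be shown to reproduce the infinite system up to time $t$, although pathwise estimates give only a ballistic speed of propagation. For reversible chains, the passage from ballistic to diffusive bounds is due to Carne and Varopoulos \cite{Ca,Va}. Our generator is not symmetric, but velocity reversal forces its spectrum near the imaginary axis to be real. This mechanism was used for small eigenvalues by H\'erau, Hitrik and Sj\"ostrand \cite{HHS}. It yields a resolvent bound that does not depend on the potential or on the number of particles, and the three lines theorem then gives the diffusive estimate.

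We close the introduction with a word on related models. Hard cores and singular or attractive potentials are not covered here, since we use $0\le V\le C$ to move a particle through the others. Dynamics that conserve momentum are not covered either. They are expected to carry sound waves, so the diffusive finite-size estimate of Section \ref{sec:fs} should fail for them.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equilibrium estimates}\label{sec:eq}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $L$ be large, let $\T_L=\R^d/L\Z^d$, and let $\mu_L$ be the grand canonical measure on $\T_L$ with activity $z$, energy $H=\sum_{i<j}V(x_i-x_j)$ and standard Gaussian velocities. The symbols $\E$, $\norm{\cdot}_p$, $\norm{\cdot}=\norm{\cdot}_2$ and $\ip{u,w}=\E[\bar uw]$ refer to $\mu_L$. We write $N=N(\T_L)$ and
\[
\Gamma(u)=\E\sum_i\big(|\nabla_{x_i}u|^2+|\nabla_{v_i}u|^2\big).
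\]

We write $X\preceq Y$ if $X\le C_\eps(L^\eps Y+L^{-1/\eps})$ for every $\eps>0$. An event is \emph{negligible} if its probability is $\preceq0$. A family of functions $u$ is \emph{tempered} if there is $q$ such that $\norm{u}_p\le C_pL^q$ for all $p<\infty$. Such functions may be discarded on negligible events. For a random variable $X$ and a number $Y$ lying between two fixed powers of $L$, we write $X\prec Y$ if $\norm{X}_p\preceq Y$ for all $p<\infty$. In that case $\{|X|>L^\eps Y\}$ is negligible, and therefore
\begin{equation}\label{rule}
\norm{Xu}\preceq Y\norm{u}\quad\text{for tempered }u.
\end{equation}
Constants may depend on $d,V,z,\gamma$ and on the constants in the definitions of local functions, observables and tempered families. They are uniform in all other variables, such as times and wave numbers. We fix
\[
\alpha=\frac1{8d},\qquad \beta=\frac{\alpha}{2d+8},\qquad \eta=\frac{\beta}{12d}.
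\]

Let $r(x)=r(x,\omega)=z\exp(-\sum_jV(x-x_j))\le z$. The Gibbs measures are stochastically dominated by the Poisson process of intensity $z$ \cite{GK}. For functions of the positions they satisfy the Georgii--Nguyen--Zessin identity \cite{NZ}
\begin{equation}\label{GNZ}
\E\sum_{x\in\omega}h(x,\omega\setminus x)=\E\int r(x,\omega)h(x,\omega)\,dx .
\end{equation}

For a local function $g$ and $k\in(2\pi/L)\Z^d$, set
\[
a_L(g)=\Cov_{\mu_L}(g,N),\qquad \hat g_k=\int_{\T_L}e^{ik\cdot x}\tau_x(g-\E g)\,dx,\qquad \hat\rho_k=\sum_je^{ik\cdot x_j}-\mathbf 1_{k=0}\,\E N,
\]
and let $\rho_L=L^{-d}\E N$ and $\chi_L=a_L(n_\zeta)=L^{-d}\Var N$. We have $\tau_h\hat g_k=e^{-ik\cdot h}\hat g_k$, and $g-\E g=L^{-d}\sum_k\hat g_k$ is an orthogonal expansion. By Lemma \ref{mixing}, covariances of local functions decay exponentially, uniformly in $L$, and $\rho_L,\chi_L,a_L(g)$ differ from $\rho,\chi,a(g)$ by $O(e^{-cL})$. Translation invariance gives $\ip{\hat\rho_k,\hat g_k}=L^d\ip{\hat\rho_k,g}$. Cutting the torus into cubes of size of order one, we obtain
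\begin{equation}\label{static}
\norm{\hat g_k}+\norm{\hat\rho_k}\le CL^{d/2},\qquad \ip{\hat\rho_k,\hat g_k}=L^d\big(a_L(g)+O(|k|)\big),\qquad \widehat{(n_\zeta)}_k=(1+O(|k|))\hat\rho_k .
\end{equation}
By \eqref{GNZ}, $\rho_L=\E r(0)\ge z(1-z\kappa)$. The same identity gives $\E N=\Cov(N,N-\int r)\le C\chi_L^{1/2}L^d$. Hence $\rho>0$ and $\chi>0$.

We divide $\T_L$ into $M=m^d\le L^{1/4}$ cubes $Q$ of side $R=L/m$, and put
\[
\sigma=R^{d/2},\qquad \bN=(N(Q))_Q,\qquad \Pi u=\E[u\,|\,\bN],\qquad A_Q=\int_Qr(x)\,dx .
\]
Lemma \ref{moments} and Jensen's inequality give
\begin{equation}\label{conc}
|N(Q)-\rho_L\sigma^2|+|A_Q-\rho_L\sigma^2|+|\Pi A_Q-\rho_L\sigma^2|\prec\sigma .
\end{equation}

We begin with a Poincar\'e inequality at fixed $\bN$. The proof uses a jump dynamics of the kind studied in \cite{BCDP} and a standard coupling argument (cf. \cite{BD}).

\begin{lemma}\label{poincare}
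If $u$ is tempered, then $\norm{u-\Pi u}^2\preceq R^2\Gamma(u)$.
\end{lemma}

\begin{proof}
By the Gaussian Poincar\'e inequality and Jensen's inequality, we may average $u$ over the velocities. If $S$ is one of the cubes or the whole torus, put
\[
I_S=\frac1{|S|}\,\E\int_S\int_Sr(x)r(y)|u(\omega\cup x)-u(\omega\cup y)|^2\,dx\,dy .
\]
The supremum of $1/r$ over a unit cube has bounded moments of all orders, by Poisson domination. Thus $\sup_{\T_L}1/r\prec1$. Where $\inf r\ge L^{-\eps}$ we use the Euclidean Poincar\'e inequality on $S$. The complementary event contributes $\preceq0$, by H\"older's inequality and \eqref{GNZ}. Applying \eqref{GNZ} to the gradient term, we find
\begin{equation}\label{move}
I_S\preceq|S|^{2/d}\,\E\sum_{x_i\in S}|\nabla_{x_i}u|^2 .
\end{equation}

Fix $z'>z$ with $3z'\kappa<1$. By \eqref{conc}, we need only consider values of $\bN$ with $N(Q)\le z'R^d$ for all $Q$. Fix such a value, and label the particles so that particle $i$ lies in a prescribed cube $Q_i$. Consider the chain in which each particle, at rate one, proposes a uniform point $y\in Q_i$ and moves there with probability $p_i(y)=\exp(-\sum_{j\ne i}V(y-x_j))$. It is reversible for the conditional Gibbs measure.

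Run two copies with the same proposals and the same acceptance variables, and let $J$ be the set of labels whose positions differ. A label in $J$ leaves it at rate $R^{-d}\int_{Q_i}\min(p_i,p_i')$. Any other label enters it at rate $R^{-d}\int_{Q_i}|p_i-p_i'|$. So the drift of $|J|$ is at most
\[
-\sum_{i\in J}R^{-d}\int_{Q_i}p_i+\sum_{i}R^{-d}\int_{Q_i}|p_i-p_i'| .
\]
At distance more than one from $\partial Q_i$, only the particles of $Q_i$ affect $p_i$. Hence $R^{-d}\int_{Q_i}p_i\ge1-2d/R-z'\kappa$. Moreover,
\[
|p_i-p_i'|(y)\le\sum_{j\in J}\big(2-e^{-V(y-x_j)}-e^{-V(y-x_j')}\big),\qquad \sum_iR^{-d}\mathbf 1_{Q_i}\le z' .
\]
The drift is therefore at most $-(1-2d/R-3z'\kappa)|J|\le-c|J|$. The chain thus converges in total variation at exponential rate $c$, and by reversibility its spectral gap is at least $c$. We average the resulting Poincar\'e inequality over $\bN$ and use \eqref{GNZ}. This gives $\norm{u-\Pi u}^2\preceq\sum_QI_Q$, and \eqref{move} completes the proof.
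\end{proof}

Next we show that the law of $\bN$ is almost invariant under shifts much smaller than $\sigma$.

\begin{lemma}\label{shift}
Fix $\theta>0$. Let $\Phi:\Z^M\to\mathbb C$ be bounded by a fixed power of $L$, and let $j\in\Z^M$ satisfy $|j|_1\le\sigma L^{-\theta}$. Then
\[
\norm{\Phi(\bN+j)}\preceq\norm{\Phi(\bN)},\qquad |\E\Phi(\bN+j)-\E\Phi(\bN)|\preceq\frac{|j|_1}{\sigma}\norm{\Phi(\bN)} .
\]
\end{lemma}

\begin{proof}
Let $\pp(n)=\PP(\bN=n)$ and let $e_Q$ be the coordinate vectors of $\Z^M$. By \eqref{GNZ},
\begin{equation}\label{ratio}
(n_Q+1)\,\pp(n+e_Q)=\pp(n)\,\E[A_Q\,|\,\bN=n].
\end{equation}
Fix $0<\eps<\min(\theta,1/4)$. Let $\mathcal G$ be the set of $n$ such that, for every $Q$, both $n_Q$ and $\E[A_Q|\bN=n]$ are within $L^\eps\sigma$ of $\rho_L\sigma^2$. Let $\mathcal G'$ be the set of $n\in\mathcal G$ with $n-e_Q\in\mathcal G$ for every $Q$. The event $\bN\notin\mathcal G$ is negligible by \eqref{conc}. So is the event $\bN\notin\mathcal G'$, since $\pp(n+e_Q)\le zR^d\pp(n)$ whenever $\pp(n)>0$. For $n\in\mathcal G'$, \eqref{ratio} gives
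\[
|\log\pp(n\pm e_Q)-\log\pp(n)|\le C_1L^\eps/\sigma .
\]

Join $0$ to $j$ by a lattice path $(j_s)$ of length $|j|_1$. If $s$ is the first index with $n+j_s\notin\mathcal G'$, then $\pp(n)\le2\pp(n+j_s)$. For each $s$, the total mass of such $n$ is thus at most $2\PP(\bN\notin\mathcal G')$. It follows that, outside a negligible event, $\bN$ belongs to
\[
S_j=\big\{n:\ \pp(n)\pp(n+j)>0,\ |\log\pp(n+j)-\log\pp(n)|\le C_1L^\eps|j|_1/\sigma\big\}.
\]
The same is true for $S_{-j}=S_j+j$. Up to errors $\preceq0$, we therefore have $\E\Phi(\bN+j)=\sum_{n\in S_{-j}}\pp(n-j)\Phi(n)$ and $\E\Phi(\bN)=\sum_{n\in S_{-j}}\pp(n)\Phi(n)$. This gives the second estimate. The first follows by applying these identities to $|\Phi|^2$.
\end{proof}

If $u$ is tempered, we can write $\Pi u=F(\bN)$ outside a negligible event, with $F:\Z^M\to\mathbb C$ bounded by a fixed power of $L$. Indeed, we set $F=0$ wherever the conditional expectation is undefined or exceeds a large enough power. By Lemma \ref{shift}, this truncation affects $F(\bN+e_Q)$ only on a negligible event. If $u$ depends only on the positions, \eqref{GNZ} and \eqref{ratio} then show that, outside a negligible event,
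\begin{equation}\label{raise}
(\Pi A_Q)\,F(\bN+e_Q)=\Pi U_Q,\qquad U_Q:=\int_Qr(x)\,u(\omega\cup x)\,dx .
\end{equation}

The following lemma provides the high-frequency part of our Nash inequality.

\begin{lemma}\label{translation}
If $u$ is tempered and $|h|\le L^{1-\beta}$, then
\[
\norm{\tau_hu-u}\preceq L^{-\eta}\big(\norm{u}+L\,\Gamma(u)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Put $\mathcal S=\norm{u}+L\Gamma(u)^{1/2}$. As before, we may assume that $u$ depends only on the positions. Take $m=\lfloor L^\eta\rfloor$, so that $M^{3/2}\le L^{\beta/8}$. By Lemma \ref{poincare},
\begin{equation}\label{tr1}
\norm{u-F(\bN)}\preceq L^{-\eta}\mathcal S .
\end{equation}

We first estimate the effect on $F$ of moving one particle. By the Cauchy--Schwarz inequality, \eqref{GNZ} and \eqref{move},
\[
\norm{U_Q}^2\le z\sigma^2\,\E[N(Q)|u|^2]\preceq\sigma^4\norm{u}^2,\qquad
\norm{A_{Q'}U_Q-A_QU_{Q'}}^2\le z^2\sigma^4L^dI_{\T_L}\preceq\sigma^6M\mathcal S^2 .
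\]
By \eqref{conc} and \eqref{rule}, replacing $A_Q,A_{Q'}$ by $\Pi A_Q,\Pi A_{Q'}$ changes the last difference by $\preceq\sigma^3\norm{u}$ in norm. We then apply $\Pi$, use \eqref{raise}, and divide by $\Pi A_Q\,\Pi A_{Q'}$, which exceeds $c\sigma^4$ outside a negligible event. This yields
\begin{equation}\label{gradF}
\norm{F(\bN+e_Q)-F(\bN+e_{Q'})}\preceq M^{1/2}\sigma^{-1}\mathcal S .
\end{equation}

We now smooth $F$ along the lattice $\mathcal Z=\{j\in\Z^M:\sum_Qj_Q=0\}$. Fix a cube $Q_0$, let $s=\sigma L^{-\beta/4}\ge1$, and let $\qq$ be the probability on $\mathcal Z$ proportional to $\exp(-\sum_{Q\ne Q_0}|j_Q|/s)$. Set
\[
\tilde F(n)=\sum_{j\in\mathcal Z}\qq(j)F(n+j).
\]
The coordinates $j_Q$, $Q\neq Q_0$, are independent under $\qq$, so $\qq(|j|_1>L^\eps Ms)\preceq0$. Every other $j$ is joined to $0$ by at most $L^\eps Ms$ steps of the form $e_Q-e_{Q'}$. For small $\eps$, Lemma \ref{shift} applies along this path. Thus \eqref{gradF} gives
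\begin{equation}\label{tr2}
\Vert\tilde F(\bN)-F(\bN)\Vert\preceq M^{3/2}s\sigma^{-1}\mathcal S\le L^{-\beta/8}\mathcal S .
\end{equation}

Let $\bN'=\tau_h\bN$ be the numbers of particles in the cubes $Q+h$. Then $\bN'-\bN\in\mathcal Z$. The sets $Q\setminus(Q+h)$ and $(Q+h)\setminus Q$ have equal volumes, so Lemma \ref{moments} gives
\[
|\bN'-\bN|_1\prec M\big(R^{d-1}L^{1-\beta}\big)^{1/2}\le M^{3/2}\sigma L^{-\beta/2}\le sL^{-\beta/8}.
\]
By the form of $\qq$, whenever $n'-n\in\mathcal Z$ we have
\[
|\tilde F(n')-\tilde F(n)|\le\big(e^{|n'-n|_1/s}-1\big)\sum_j\qq(j)|F(n+j)| .
\]
Using Lemma \ref{shift} once more, we get $\Vert\tilde F(\bN')-\tilde F(\bN)\Vert\preceq L^{-\beta/8}\norm{u}$. Since $\tau_h$ is an isometry and $\eta\le\beta/8$, the lemma follows from this bound, \eqref{tr1} and \eqref{tr2}.
\end{proof}

The last equilibrium estimate is a quantitative form of the Boltzmann--Gibbs principle of \cite{BR,Sp}.

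\begin{lemma}\label{BG}
If $g$ is local with $a_L(g)=0$ and $u$ is tempered, then for every $k$,
\[
|\ip{\hat g_k,u}|\preceq L^{d/2-\alpha}\big(\norm{u}+L\,\Gamma(u)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Take $m=\lfloor L^{1/(4d)}\rfloor$. We have $|\ip{\hat g_k,u}|\le\norm{\Pi\hat g_k}\norm{u}+\norm{\hat g_k}\norm{u-\Pi u}$. In view of Lemma \ref{poincare}, it suffices to prove
\begin{equation}\label{BG0}
\norm{\Pi\hat g_k}^2\preceq L^{d-1/4}.
\end{equation}
We may assume that $g$ is centred and depends only on the positions. Let $F$ and $U_Q$ be associated with $\hat g_k$ as in \eqref{raise}. Adding one particle changes $\hat g_k$ by $\prec1$, and $\hat g_k\prec L^{d/2}$. Hence $U_Q-(\Pi A_Q)\hat g_k\prec\sigma^2+\sigma L^{d/2}$. By \eqref{raise}, the function $\Phi_Q(n)=\bar F(n+e_Q)-\bar F(n)$ satisfies
\begin{equation}\label{BG1}
\norm{\Phi_Q(\bN)}\preceq M^{1/2}.
\end{equation}

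Up to an error $\preceq0$,
\[
\norm{\Pi\hat g_k}^2=\int_{\T_L}e^{ik\cdot x}\,\E\big[\tau_xg\,\bar F(\bN)\big]\,dx .
\]
Let $\ell_*=(\log L)^2$, and let $Q^\circ$ consist of the points of $Q$ at distance more than $\ell_*$ from $\partial Q$. By Lemma \ref{moments}, the complement of $\bigcup Q^\circ$ contributes $\preceq(L^d/R)^{1/2}L^{d/2}\le L^{d-3/8}$.

For $x\in Q^\circ$, put $\nu_x=N(x+B_{\ell_*})$. The vector $\bN-\nu_xe_Q$ depends only on the particles outside $x+B_{\ell_*}$. By Lemma \ref{mixing}, we may therefore subtract $\bar F(\bN-\nu_xe_Q)$ from $\bar F(\bN)$ at a cost $\preceq0$. The event $\nu_x>\ell_*^{d+1}$ is negligible. So the contribution of $Q^\circ$ is, up to an error $\preceq0$,
\begin{equation}\label{BG2}
\sum_{1\le j\le\ell_*^{d+1}}\E\Big[\Big(\int_{Q^\circ}e^{ik\cdot x}\,\tau_xg\,\mathbf 1_{\nu_x=j}\,dx\Big)\sum_{l=1}^j\Phi_Q(\bN-le_Q)\Big].
\end{equation}
Let $c_j=\E[g\mathbf 1_{\nu_0=j}]$ and $w_Q=\int_{Q^\circ}e^{ik\cdot x}dx$, so that $|w_Q|\le\sigma^2$. By Lemma \ref{moments}, the integral in \eqref{BG2} differs from $c_jw_Q$ by $\prec\sigma$. By Lemma \ref{shift} and \eqref{BG1},
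\[
\norm{\Phi_Q(\bN-le_Q)}\preceq M^{1/2},\qquad |\E\Phi_Q(\bN-le_Q)-\E\Phi_Q(\bN)|\preceq M^{1/2}\sigma^{-1}.
\]
Thus \eqref{BG2} equals $w_Q\,\E\Phi_Q(\bN)\sum_jjc_j$ up to an error $\preceq M^{1/2}\sigma$. But $\sum_jjc_j$ differs by $\preceq0$ from $\E[g\nu_0]$, and hence from $a_L(g)=0$. Summing over $Q$ leaves $M^{3/2}\sigma=ML^{d/2}\le L^{d-1/4}$, which proves \eqref{BG0}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Energy estimates}\label{sec:energy}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $P_t=e^{t\cL}$ is the semigroup of \eqref{LG} on $\T_L$. It commutes with translations and contracts every $L^p(\mu_L)$, so it preserves temperedness uniformly in time. Let $\Theta$ be the reversal of all velocities, and let $u^-=(u-\Theta u)/2$. By Lemma \ref{resolvent}, $P_t^*=\Theta P_t\Theta$. Consequently $u_t=P_tu$ satisfies
\begin{equation}\label{reversal}
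\norm{u_t}^2=\ip{\Theta u,u_{2t}}+2\norm{u_t^-}^2 .
\end{equation}
Also $\norm{u^-}^2\le\Gamma(u)$, by the Gaussian Poincar\'e inequality.

We first show that the energy lost in a unit of time controls the full gradient.

\begin{lemma}\label{dissipation}
If $u$ is tempered, then $\Gamma(P_1u)\preceq\norm{u}^2-\norm{P_1u}^2$.
\end{lemma}

\begin{proof}
Fix the number of particles, and suppose first that $u$ is bounded. Given a unit vector $(e,e')\in\R^{2dN}$, let $\varphi:[0,1]\to\R^{dN}$ be the cubic polynomial with $(\varphi,\varphi')(0)=(e,e')$ and $(\varphi,\varphi')(1)=0$. If $(x,v)$ solves \eqref{LG}, then $(x+\eps\varphi,v+\eps\varphi')$ has the same value at time $1$ and solves \eqref{LG} with the additional force
\[
\eps(\varphi''+\gamma\varphi')+\nabla H(x+\eps\varphi)-\nabla H(x).
\]
This force is bounded by $C_N\eps$. Following \cite{GW}, we remove it by Girsanov's theorem and differentiate at $\eps=0$:
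\[
\partial_{(e,e')}P_1u(\omega_0)=-\frac1{\sqrt{2\gamma}}\,\E\Big[u(\omega_1)\int_0^1\big(\varphi''+\gamma\varphi'+\nabla^2H(x(s))\varphi\big)\cdot dW\,\Big|\,\omega_0\Big].
\]
The operator norm of $\nabla^2H$ is at most $Cn_*$, where $n_*=\sup_xN(x+B_1)\prec1$. The stochastic integral is centred, so the Cauchy--Schwarz inequality gives
\[
|\nabla P_1u|^2\le C\big(P_1|u|^2-|P_1u|^2\big)\int_0^1P_s(1+n_*^2)\,ds .
\]
This extends to $u\in L^2$ by approximation, since $n_*\le N$. The last factor is $\prec1$, and we conclude by \eqref{rule}.
\end{proof}

We next treat the low frequencies.

\begin{lemma}\label{low}
Let $g$ be local, $|k|\le L^{\beta-1}$ and $0<t\le L^2$. Then
\begin{align}
\Big\Vert P_t\Big(\hat g_k-\frac{a(g)}\chi\hat\rho_k\Big)\Big\Vert&\preceq L^{(d-\alpha)/2}\,(L^2/t)^{1/4},\label{low1}\\
\Vert P_t\hat\rho_k-e^{-D|k|^2t}\hat\rho_k\Vert&\preceq L^{(d-\alpha)/2+2\beta}.\label{low2}
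\end{align}
\end{lemma}

\begin{proof}
Terms of norm $O((|k|+e^{-cL})L^{d/2})$ are smaller than both right-hand sides. By \eqref{static}, we may thus replace $g$ by $g-(a_L(g)/\chi_L)n_\zeta$ in the proof of \eqref{low1}. It then suffices to bound $u_t=P_t\hat g_k$ when $a_L(g)=0$ and $t\ge1$.

Summing Lemma \ref{dissipation} gives $\sum_{1\le n\le2t}\Gamma(u_n)\preceq L^d$. Hence there is an integer $1\le n\le t$ with $\Gamma(u_n)+\Gamma(u_{2n})\preceq L^d/t$. We use \eqref{reversal}, and Lemma \ref{BG} for $\Theta g$:
\[
\norm{u_t}^2\le\norm{u_n}^2\le|\ip{\Theta\hat g_k,u_{2n}}|+2\Gamma(u_n)\preceq L^{d-\alpha}\Big(1+\frac L{\sqrt t}\Big)+\frac{L^d}t .
\]
This proves \eqref{low1}.

The estimate \eqref{low2} is trivial for $k=0$. For $k\ne0$, put $\xi=k/|k|$. We correct the density by the momentum, as is usual for this model \cite{OV,OT}:
\[
J_k=\sum_j(\xi\cdot v_j)e^{ik\cdot x_j},\qquad Z_k=\hat\rho_k+\frac{i|k|}\gamma J_k,\qquad \norm{J_k}^2=\rho_LL^d .
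\]
Since $\nabla V$ is odd, a direct computation gives $\cL Z_k=-\gamma^{-1}|k|^2\Sigma_k$, where $\Sigma_k=\sum_je^{ik\cdot x_j}T_j$ and
\[
T_j=(\xi\cdot v_j)^2+\frac i{2|k|}\sum_{l\ne j}\xi\cdot\nabla V(x_j-x_l)\big(1-e^{-ik\cdot(x_j-x_l)}\big).
\]
We have $\Sigma_k=\hat h_k$ for $h=\sum_j\zeta(x_j)e^{ik\cdot x_j}T_j$, which is local with constants independent of $k$. From $\cL^*\hat\rho_k=-i|k|J_k$ and $\ip{J_k,\hat\rho_k}=0$ we obtain
\[
\ip{\hat\rho_k,\Sigma_k}=-\frac{\gamma}{|k|^2}\ip{\cL^*\hat\rho_k,Z_k}=\rho_LL^d .
\]
By \eqref{static}, $a(h)=\rho+O(|k|)$. So \eqref{low1} applies to $w=\Sigma_k-(\rho/\chi)Z_k$. Finally, $\cL Z_k=-D|k|^2Z_k-\gamma^{-1}|k|^2w$, and Duhamel's formula gives
\[
\Vert P_tZ_k-e^{-D|k|^2t}Z_k\Vert\le\frac{|k|^2}\gamma\int_0^{L^2}\norm{P_sw}\,ds\preceq|k|^2L^2L^{(d-\alpha)/2}.
\]
This implies \eqref{low2}.
\end{proof}

We can now describe the semigroup at times slightly shorter than $L^2$.

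\begin{proposition}\label{torus}
Let $Y^L_t=L^{-d}\sum_ke^{-D|k|^2t}\hat\rho_k$. If $f$ is local and $L^{2-\eta}\le t\le L^2$, then
\[
\Big\Vert P_tf-\E f-\frac{a(f)}\chi Y^L_t\Big\Vert\preceq L^{-d/2-\alpha/4}.
\]
\end{proposition}

\begin{proof}
There are $O(L^{\beta d})$ wave numbers with $|k|\le L^{\beta-1}$. By orthogonality and Lemma \ref{low}, their contribution to the squared norm is
\[
\preceq L^{-2d}L^{\beta d}L^{d-\alpha+4\beta}=L^{-d-\alpha/2}.
\]
The other wave numbers contribute $\preceq0$ to $Y_t^L$, by \eqref{static}.

It remains to treat $u_t=P_tu$, where $u=L^{-d}\sum_{|k|>L^{\beta-1}}\hat f_k$. This function is tempered, being $f-\E f$ minus its low frequencies. The average of $\norm{\tau_hu_t-u_t}^2$ over $|h|\le L^{1-\beta}$ is at least $c\norm{u_t}^2$. We apply Lemma \ref{translation}, absorb its first term, and use Lemma \ref{dissipation}:
\[
\norm{u_{n+1}}^2\preceq L^{2-2\eta}\,\Gamma(u_{n+1})\preceq L^{2-2\eta}\big(\norm{u_n}^2-\norm{u_{n+1}}^2\big).
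\]
Iteration gives $\norm{u_n}^2\preceq\exp(-nL^{-2+3\eta/2})$. Hence $\norm{u_t}\preceq0$ for $t\ge L^{2-\eta}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite-size estimates}\label{sec:fs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now compare systems of different sizes. Configurations on a torus are regarded as periodic configurations in $\R^d$, and $\ip{x}=(1+|x|^2)^{1/2}$.

Let $\omega_0$ have law $\mu_L$, and let $\omega_0'$ have law $\mu_{2L}$ or $\mu$. By Lemma \ref{mixing}, we can couple them so that they agree in $B_{L/4}$ with probability at least $1-Ce^{-cL}$. On that event we \emph{pair} the corresponding particles in $B_{L/4}$, and drive the two members of each pair by the same Brownian motion. All other particles, including the periodic images, are unpaired. Put
\[
\sd_i=\min\big(1,|x_i-x_i'|+|v_i-v_i'|\big)
\]
for paired particles, and $\sd_i=1$ for unpaired ones. Let $y_j$ run over the positions in both configurations, and define
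\[
\cD=\sum_je^{-\ip{y_j}}\sd_j .
\]
For an observable $f$ we then have
\begin{equation}\label{Dbasic}
\norm{\cD(0)}\le Ce^{-cL},\qquad |f(\omega)-f(\omega')|\le C\big(\fm(\omega)+\fm(\omega')\big)^q\,\cD .
\end{equation}
Indeed, if $\cD<e^{-\ip{\ell}}$, then every particle of either configuration in $B_\ell$ has $\sd_i<1$, and we apply \eqref{Lip} to these pairs. Otherwise we use the growth bound on $f$.

\begin{proposition}\label{finite}
Fix $\theta>0$ and observables $f,g$. If $|x|\le L/8$ and $1\le t\le L^{2-\theta}$, then
\[
\big|\ip{\tau_xg,P_tf}_{\mu_L}-\ip{\tau_xg,P_tf}_{\mu_{2L}}\big|\preceq0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a cut-off that preserves the Gibbs measure.} Let $K=L^{\theta/16}$ and $\psi(x)=e^{-2\ip{x}}$. Let $\vartheta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On both tori, put
\[
\mathcal E_i=|v_i|^2+\sum_j\psi(x_i-x_j),\qquad \vartheta_i=\vartheta(\mathcal E_i/K),
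\]
where the sum runs over the whole periodic configuration. We keep the friction and the noise in \eqref{LG}, and replace the Hamiltonian vector field $(v_i,-\nabla_{x_i}H)$ by
\[
b_i=\big(\vartheta_iv_i-\nabla_{v_i}\vartheta_i,\ -\vartheta_i\nabla_{x_i}H+\nabla_{x_i}\vartheta_i\big).
\]
With $\mathcal H=H+\sum_i|v_i|^2/2$, we have $e^{-\mathcal H}b_i=(-\nabla_{v_i},\nabla_{x_i})(\vartheta_ie^{-\mathcal H})$, which is divergence free. The first component of $b_i$ is odd in $v$ and the second is even. So Lemma \ref{resolvent} applies to the modified dynamics.

The two dynamics coincide as long as $\max_i\mathcal E_i\le K$. We apply It\^o's formula and Doob's inequality to the sum of $\mathcal E_i^p$ over one period, under the original stationary dynamics. This gives $\E\sup_{s\le L^2}\sum_i\mathcal E_i^p\le C_pL^{d+2}$ for every integer $p\ge2$. Hence the two dynamics agree up to time $L^2$ outside a negligible event. It suffices to estimate
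\[
\Delta(s)=\ip{\tau_xg,P^K_sf}_{\mu_L}-\ip{\tau_xg,P^K_sf}_{\mu_{2L}},
\]
where $P^K_s$ denotes the modified semigroups.

\emph{Step 2: ballistic propagation.} Let $\Psi=(\psi,\nabla\psi,\nabla V)$, so that $|\Psi|+|\nabla\Psi|\le C\psi$. We can write $b_i=\mathcal B(v_i,\sum_j\Psi(x_i-x_j))$. The second argument lies in the convex cone $\{(q_0,q_1,q_2):|q_1|+|q_2|\le Cq_0\}$. There $\mathcal B$ and its gradient are bounded by $CK$, and $\mathcal B$ vanishes if $q_0\ge2K$.

Call a particle \emph{active} if $\mathcal E_i\le2K$. A unit cube contains at most $CK$ active particles. Consider a pair with $\sd_i<1$. If neither member is active, then $b_i=b_i'=0$. If, say, $x_i$ is active, then
\begin{equation}\label{bLip}
|b_i-b_i'|\le CK\min\Big(1,\ K\sd_i+\sum_j\psi(x_i-y_j)\sd_j\Big).
\end{equation}
To see this, note that a pair with $\sd_j<1$ changes the argument of $\mathcal B$ by at most $C\psi(x_i-x_j)(\sd_i+\sd_j)$, while a particle with $\sd_j=1$ changes it by at most $C\psi(x_i-y_j)$. For every $y$,
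\begin{equation}\label{Schur}
\sum_{i\text{ active}}e^{-\ip{x_i}}\psi(x_i-y)\le CKe^{-\ip{y}} .
\end{equation}
The noises cancel within each pair, friction can only decrease $\sd_i$, and the positions move with speed at most $CK$. Therefore $d\cD/ds\le CK^2\cD$ for almost every $s$. With \eqref{Dbasic}, this gives in particular
\begin{equation}\label{cone}
|\Delta(s)|\le C\min\big(1,e^{CK^4s-cL}\big),\qquad s\ge0 .
\end{equation}

\emph{Step 3: analytic continuation.} By \eqref{cone}, the Laplace transform of $\Delta$ satisfies $|\hat\Delta(\lambda)|\le Ce^{-cL/K^4}$ for $\re\lambda\ge1$. It is a difference of two matrix elements of resolvents. Lemmas \ref{resolvent} and \ref{lines} thus give
\[
\sup_{\re\lambda=1/t}|\hat\Delta(\lambda)|\le Ct\exp\Big(-\frac{cL}{K^4\sqrt t}\Big)\le CL^2e^{-cL^{\theta/4}} .
\]
This bounds the Fourier transform of $\phi(s)=e^{-s/t}\Delta(s)\mathbf 1_{s\ge0}$. On the other hand, \eqref{Lip} and stationarity give $|\phi(s)-\phi(t)|\le L^C|s-t|^{1/2}$ for all $s\in\R$. Convolving $\phi$ with a Gaussian of width $h$, we obtain
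\[
|\phi(t)|\le L^Ch^{1/2}+Ch^{-1}L^2e^{-cL^{\theta/4}} .
\]
We take $h$ to be an arbitrarily large negative power of $L$, and conclude that $|\Delta(t)|\preceq0$.
\end{proof}

The infinite system is reached by a simpler argument at fixed time.

\begin{lemma}\label{limit}
For every equilibrium solution, all observables $f,g$ and every $t\ge0$,
\[
\lim_{L\to\infty}\ip{g,P_tf}_{\mu_L}=\E[g(\omega_0)f(\omega_t)].
\]
\end{lemma}

\begin{proof}
Couple the given solution with the dynamics on $\T_L$ as above, with no cut-off. Let $\nu_j$ be the speed of the particle at $y_j$ plus the number of particles of both configurations within distance $2$ of it. For a pair with $\sd_i<1$, the forces differ by at most $C\sum_{|y_j-x_i|\le2}(\sd_i+\sd_j)$. Thus
\[
\frac{d\cD}{ds}\le C\sum_je^{-\ip{y_j}}\nu_j\sd_j\le C\Lambda\cD+C\mathcal R,\qquad \Lambda=\max_{|y_j|\le L}\nu_j,\qquad \mathcal R=\sum_{|y_j|>L}e^{-\ip{y_j}}\nu_j .
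\]
At each time, Poisson domination gives $\E\Lambda\le CL^{1/4}$ and $\E\mathcal R\le Ce^{-L/2}$. So $\int_0^t\Lambda\,ds\le L^{1/2}$ with probability tending to one. By Gronwall's inequality, $\cD(t)\to0$ in probability. The claim follows from \eqref{Dbasic} and the uniform moment bounds on $f$ and $g$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{main}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We treat the Langevin gas first, and then give the changes needed for Brownian particles. We may assume that $t$ is large. On each torus we write $f^\circ=f-\E f$. Note that $2\delta=\alpha/10$.

\begin{proof}[Proof for the system \eqref{LG}]
\emph{Step 1: correlations in the diffusive region.} Define $L_t$ by $L_t^{2-\eta/2}=t$, and suppose first that $L_t\le L\le2L_t$. We have
\begin{equation}\label{split}
\ip{\tau_xg^\circ,P_tf^\circ}=\ip{\tau_x\Theta P_{t/2}\Theta g^\circ,P_{t/2}f^\circ},
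\end{equation}
and Proposition \ref{torus} applies to both factors, with $a(\Theta g)=a(g)$. By \eqref{static} and Poisson summation, for $|x|\le L/8$,
\[
\ip{\tau_xY^L_{t/2},Y^L_{t/2}}=L^{-2d}\sum_ke^{ik\cdot x-D|k|^2t}\norm{\hat\rho_k}^2=\chi G_t(x)+O\big(t^{-(d+1)/2}\big).
\]
In particular $\Vert Y^L_{t/2}\Vert\le Ct^{-d/4}$. Since $t^{-d/4}L^{-d/2-\alpha/5}\le t^{-d/2-2\delta}$, we obtain
\begin{equation}\label{step1}
\ip{\tau_xg^\circ,P_tf^\circ}_{\mu_L}=\frac{a(f)a(g)}\chi G_t(x)+O\big(t^{-d/2-2\delta}\big),\qquad |x|\le\sqrt t\log t .
\end{equation}
We now double the side repeatedly and use Proposition \ref{finite} with $\theta=\eta/2$. The errors sum to less than any power of $1/t$. Hence \eqref{step1} holds uniformly for all $L\ge L_t$.

\emph{Step 2: the estimate in $L^2$.} Let $L\ge t$ and $u_s=P_sf^\circ$. For initial data in the domain of $\cL$, \eqref{reversal} and \eqref{odd} give
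\[
\frac d{ds}\norm{u_s}^2+\gamma\norm{u_s}^2\le\gamma\ip{\Theta u_0,u_{2s}} .
\]
The integrated inequality holds for all data in $L^2$, by density. Using \eqref{step1} with $g=\Theta f$, we get
\[
\norm{u_t}^2\le Ce^{-\gamma t/2}+\gamma\int_{t/2}^te^{-\gamma(t-s)}\ip{\Theta f^\circ,u_{2s}}\,ds\le\frac{a(f)^2}\chi G_{2t}(0)+Ct^{-d/2-2\delta}.
\]
Set
\[
\tilde Y_t=\int_{|y|\le\sqrt t\log t}G_t(y)\,\tau_yn_\zeta^\circ\,dy .
\]
The exponential decay of static covariances gives
\begin{equation}\label{YY}
\ip{\tau_x\tilde Y_t,\tilde Y_t}=\chi G_{2t}(x)+O\big(t^{-(d+1)/2}\big),\qquad |x|\le L/4,
\end{equation}
and \eqref{step1} with $g=n_\zeta$ gives $\ip{\tilde Y_t,u_t}=a(f)G_{2t}(0)+O(t^{-d/2-2\delta})$. When we expand the following square, the leading terms cancel:
\begin{equation}\label{step2}
\Big\Vert P_tf^\circ-\frac{a(f)}\chi\tilde Y_t\Big\Vert^2_{L^2(\mu_L)}\le Ct^{-d/2-2\delta}.
\end{equation}
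Inserting \eqref{step2} and \eqref{YY} into \eqref{split}, we obtain the bound in \eqref{main2} on $\T_L$ for all $|x|\le L/4$, with a constant independent of $L\ge t$.

\emph{Step 3: infinite volume.} For fixed $x$ and $t$, let $L\to\infty$. Lemma \ref{limit} gives \eqref{main2}. We can also test \eqref{step2} against an observable and pass to the limit. Since observables are dense, \eqref{step2} holds in $L^2(\mu)$. Finally, $\tilde Y_t$ is the centred sum of $\tilde G(x_i)$, where $\tilde G=\zeta*(G_t\mathbf 1_{|y|\le\sqrt t\log t})$. By Lemma \ref{mixing},
\[
\Var_\mu\sum_i(G_t-\tilde G)(x_i)\le C\sum_{y\in\Z^d}\sup_{y+[0,1]^d}|G_t-\tilde G|^2\le Ct^{-d/2-1}.
\]
This proves \eqref{main1}.
\end{proof}

\begin{proof}[Proof for the system \eqref{BP}]
We delete the velocities, take $\gamma=1$, and let $\Theta$ be the identity. Section \ref{sec:eq} is unchanged. The generator is self-adjoint with Dirichlet form $\Gamma$, so Lemma \ref{dissipation} follows from the spectral theorem. In Lemma \ref{low} we take $Z_k=\hat\rho_k$ and replace $(\xi\cdot v_j)^2$ by $1$ in $T_j$. Then $\cL\hat\rho_k=-|k|^2\Sigma_k$ and $\ip{\hat\rho_k,\Sigma_k}=|k|^{-2}\Gamma(\hat\rho_k)=\rho_LL^d$, as before. Thus Proposition \ref{torus} holds.

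In Proposition \ref{finite} we use the modified dynamics
\[
dx_i=\big(\nabla_{x_i}\vartheta_i^2-\vartheta_i^2\nabla_{x_i}H\big)\,dt+\sqrt2\,\vartheta_i\,dW_i .
\]
It is reversible for the Gibbs measure, which gives the resolvent bound \eqref{res}. Only \eqref{cone} needs a new argument. Let $b_i$ now denote the drift together with $\vartheta_i$. The bound \eqref{bLip} remains true. We square it, using the Cauchy--Schwarz inequality for the terms with $\sd_j<1$, whose weights sum to at most $CK$, and the inequality $\min(1,S)^2\le S$ for the others:
\[
|b_i-b_i'|^2\le CK^3\Big(K\sd_i^2+\sum_j\psi(x_i-y_j)\sd_j^2\Big).
\]
Choose a smooth function $\varphi$ on $\R^d$ that equals $|x|^2$ near $0$, equals $1$ outside $B_1$, and is positive away from $0$. Let $\cD_2$ be defined like $\cD$, with $\varphi(x_i-x_i')$ in place of $\sd_i$ for paired particles. The It\^o drift of each term of $\cD_2$ is at most
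\[
Ce^{-\ip{y_i}}\big(K\sd_i^2+\mathbf 1_{\sd_i<1}|b_i-b_i'|^2\big).
\]
By \eqref{Schur} and Gronwall's inequality, $\E\cD_2(s)\le Ce^{CK^4s-cL}$. Since $\cD^2\le C\cD_2\sum_je^{-\ip{y_j}}$, the estimate \eqref{cone} follows from \eqref{Dbasic} and H\"older's inequality.

In Lemma \ref{limit}, the noises still cancel in $\sd_i$, and It\^o's formula for the weights gives $d\cD\le C(\Lambda\cD+\mathcal R)\,ds$ up to a local martingale. Hence $\E[\cD(t)\exp(-C\int_0^t\Lambda\,ds)]\le C_te^{-cL}$, and again $\cD(t)\to0$ in probability. Steps 1--3 of the previous proof now apply, with the identity $\norm{u_t}^2=\ip{f^\circ,u_{2t}}$ in Step 2.
\end{proof}

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Probabilistic and analytic tools}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Mixing of the Gibbs measures}

The following property is known, and holds in a larger range of activities \cite{MP}. We include a short proof for $z\kappa<1$.

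\begin{lemma}\label{mixing}
Let $1\le\ell\le\ell'$. Two Gibbs distributions in $B_{\ell'}$ with arbitrary boundary conditions, restricted to $B_\ell$, are at total variation distance at most $C\ell^de^{-c(\ell'-\ell)}$. Consequently:
\begin{enumerate}
\item[(i)] $\mu$ is unique, and the restrictions of $\mu_L$, $\mu_{2L}$ and $\mu$ to $B_{L/4}$ are at distance at most $Ce^{-cL}$ from each other.
\item[(ii)] If $h$ depends on the particles in $B_\ell$ and $h'$ on those outside $B_{\ell'}$, then
\[
|\Cov(h,h')|\le C\ell^{d/2}e^{-c(\ell'-\ell)}\norm{h}\norm{h'}
\]
under $\mu$, and also under $\mu_L$ provided that $\ell'\le L/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each distribution is stationary for the process in which particles are born at rate $r(x,\omega)\,dx$ and die at rate one. Couple the births maximally and let common particles die together. In a stationary state of the coupled process, let $q(x)$ be the intensity of the symmetric difference. Then $q(x)=\E|r(x,\omega)-r(x,\omega')|\le z$, and
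\[
q(x)\le z\int\big(1-e^{-V(x-y)}\big)q(y)\,dy\qquad\text{for }|x|\le\ell'-1 .
\]
By iteration, $q(x)\le z(z\kappa)^{\lfloor\ell'-|x|\rfloor}$. Integration over $B_\ell$ proves the first claim. Part (i) follows by conditioning on the exterior of a ball. Part (ii) follows from Ibragimov's inequality \cite{Ib}: if conditioning on $h'$ changes the law of $h$ by at most $\phi$ in total variation, then $|\Cov(h,h')|\le2\phi^{1/2}\norm{h}\norm{h'}$ for real $h,h'$.
\end{proof}

\begin{lemma}\label{moments}
Let $\ell_*=(\log L)^2$. Suppose that $h_x$ is centred, depends only on the particles in $x+B_{\ell_*}$, and satisfies $\norm{h_x}_p\le C_p$ for all $p$. Then, for every Borel set $B\subset\T_L$,
\[
\int_Bh_x\,dx\prec(1+|B|)^{1/2},\qquad N(B)-\rho_L|B|\prec(1+|B+B_1|)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write the moment of even order $p$ as an integral over $B^p$. If one point is at distance more than $3\ell_*$ from all the others, the integrand is $\preceq0$ by Lemma \ref{mixing}. In the remaining tuples the points form at most $p/2$ clusters, so these tuples have volume at most $C_p(1+|B|)^{p/2}\ell_*^{dp}$. This proves the first bound. For the second, write $N(B)=|B_1|^{-1}\int_{B+B_1}N(B\cap(x+B_1))\,dx$.
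\end{proof}

\subsection{The resolvent and analytic continuation}

Let $\Omega=\{\re\lambda>-\gamma/4\}\setminus(-\infty,0]$.

\begin{lemma}\label{resolvent}
Let $\cL=b\cdot\nabla+\gamma\sum_i(\Delta_{v_i}-v_i\cdot\nabla_{v_i})$ on $\T_L$. Suppose that, for each number of particles, $b$ is of class $C^2$ with bounded first and second derivatives, that $\operatorname{div}(e^{-\mathcal H}b)=0$, and that $b\cdot\nabla$ anticommutes with $\Theta$. Then $\mu_L$ is invariant, $\cL^*=\Theta\cL\Theta$, and
\begin{equation}\label{odd}
\gamma\norm{u^-}^2\le-\re\ip{u,\cL u}
\end{equation}
on the domain of $\cL$. Moreover, with a constant depending only on $\gamma$,
\begin{equation}\label{res}
\norm{(\lambda-\cL)^{-1}}\le C\Big(1+\frac1{\dist(\lambda,(-\infty,0])}\Big),\qquad\lambda\in\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Fix the number of particles. The $C^2$ functions whose derivatives up to order two grow at most polynomially are preserved by the semigroup, as one sees by differentiating the flow. For such functions, integration by parts shows that $b\cdot\nabla$ is antisymmetric, and that the remaining part of $\cL$ is symmetric with form $-\gamma\norm{\nabla_vu}^2$. This gives invariance and $P_t^*=\Theta P_t\Theta$. The same functions form a core, so \eqref{odd} follows from the Gaussian Poincar\'e inequality.

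Let $\lambda\in\Omega$ be non-real, and let $h=(\lambda-\cL)u$. By \eqref{odd}, $\gamma\norm{u^-}^2\le\frac\gamma4\norm{u}^2+\norm{u}\norm{h}$. Hence
\[
\ip{\Theta u,u}=\norm{u}^2-2\norm{u^-}^2\ge\frac12\norm{u}^2-\frac2\gamma\norm{u}\norm{h}.
\]
Since $\Theta\cL$ is symmetric, $\ip{\Theta u,\cL u}$ is real. Therefore $|\im\lambda|\,\ip{\Theta u,u}\le\norm{u}\norm{h}$, and
\[
\norm{u}\le\Big(\frac4\gamma+\frac2{|\im\lambda|}\Big)\norm{h}.
\]
The adjoint satisfies the same bound, so $\lambda-\cL$ is invertible. Together with the bound $1/\re\lambda$ in the right half-plane, this gives \eqref{res}.
\end{proof}

\begin{lemma}\label{lines}
Let $F$ be holomorphic in $\Omega$ and bounded by the right-hand side of \eqref{res}. Suppose that $|F(\lambda)|\le Ce^{-T}$ for $\re\lambda\ge1$, where $T\ge0$. Then, for $t\ge1$,
\[
\sup_{\re\lambda=1/t}|F(\lambda)|\le C't\,e^{-cT/\sqrt t}.
\]
\end{lemma}

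\begin{proof}
Put $\gamma_0=\gamma/4$. The map $\lambda(w)=\sqrt{w^2+\gamma_0^2}-\gamma_0$ is a conformal bijection from $\{\re w>0\}$ onto $\Omega$, and $w^2=\lambda(\lambda+2\gamma_0)$. The identity $2(\re w)^2=|w^2|+\re w^2$ has three consequences. First, $\re\lambda\ge\re w-\gamma_0$. Second, $\dist(\lambda,(-\infty,0])\ge c\min(1,(\re w)^2)$, because $\lambda(\lambda+2\gamma_0)\le0$ on $[-\gamma_0,0]$. Third, $(\re w)^2\ge2\gamma_0\re\lambda$ when $\re\lambda>0$.

Let $w_0=\frac12\sqrt{2\gamma_0/t}$. In the strip $w_0\le\re w\le1+\gamma_0$, the function $F(\lambda(w))$ is bounded by $C't$. On the right edge it is bounded by $Ce^{-T}$. The points with $\re\lambda=1/t$ satisfy $2w_0\le\re w\le1+\gamma_0$. The three lines theorem gives the result.
\end{proof}

\end{document}
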